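\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\BALL}{\mathrm{BALL}}
\newcommand{\OMB}{\mathrm{OMB}}
\newcommand{\IP}{\mathrm{IP}}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\artanh}{artanh}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\title{Unavoidable Restrictions of Boolean Functions\\ with Large Spectral Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Boolean function on $\F_2^n$ can have large spectral norm for only three reasons. We prove that either its support lies in the ring of sets generated by $\ell(k)$ cosets, or its restriction to some affine subspace is, up to negation, the Hamming ball of radius one, the odd-max-bit function, or the inner product function, of order $k$. No norm is assumed to be bounded. It follows that in a class closed under affine restrictions, the largest spectral norm in dimension $n$ is either $O(1)$ or $\Omega(\sqrt n)$.

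One half of the proof works in every group, where it characterizes the coset ring by stability and an arithmetic connectivity condition. This extends the theorem of Cheung, Hatami, Zhao and Zilberstein on approximate spectral norms to all locally compact groups, as they asked. It also shows that the idempotent theorem for functions of norm $M$ tolerates a uniform error of $e^{-(\pi/4+o(1))M}$, and that the constant $\pi/4$ is optimal.
\end{abstract}

\section{Introduction}

For $f:\F_2^n\to\mathbb R$, let $\|f\|_A=\sum_\chi|\widehat f(\chi)|$ be its \emph{spectral norm}. Indicators of cosets have norm $1$, and Boolean operations on a few cosets keep the norm small. To make this precise in any group, let the \emph{coset complexity} of a set $A$ be the least $\ell$ such that $A$ lies in the Boolean algebra generated by $\ell$ cosets of subgroups. In a topological group the subgroups are required to be open. Coset complexity $\ell$ implies $\|\1_A\|_A\le3^\ell$ \cite[Lemma 1]{CHZZ}. The converse is the quantitative form of Cohen's idempotent theorem.

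\begin{theorem}[Green and Sanders \cite{GS1}]\label{thm:GS}
The coset complexity of $A\subseteq\F_2^n$ is bounded by a function of $\|\1_A\|_A$.
\end{theorem}

Theorem~\ref{thm:GS} says how the functions of small norm are built. We ask the opposite question: what must be present in a function whose norm is large?

\paragraph{Approximate spectral norm}
Cheung, Hatami, Zhao and Zilberstein \cite{CHZZ} answered this question for functions that are uniformly close to a function of small norm. These are the functions of bounded randomized parity query complexity. For them, a Hamming ball is the only obstruction.

\begin{theorem}[\cite{CHZZ}]\label{thm:CHZZ}
Let $A\subseteq\F_2^n$, and suppose that $\|\1_A-u\|_\infty\le\epsilon<\frac12$ and $\|u\|_A\le M$. If neither $A$ nor $A^c$ meets a $k$-dimensional affine subspace in a copy of the Hamming ball of radius one, then the coset complexity of $A$ is at most a tower of height $O(Mk/(1-2\epsilon))$.
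\end{theorem}

They asked whether this holds in all locally compact groups, and whether the tower is necessary. Their hypothesis on $u$ cannot simply be dropped, since quadratic forms contain no large balls.

\paragraph{Our contribution}
We remove the hypothesis on $u$ and find the complete list of obstructions. For $k\ge2$, consider the following Boolean functions, where $|z|$ is the Hamming weight.
\begin{itemize}
\item $\BALL_k(z)=1$ if and only if $|z|\le1$, for $z\in\F_2^k$.
\item $\OMB_k(z)=1$ if and only if $z\neq0$ and $\max\{i:z_i=1\}$ is odd, for $z\in\F_2^k$. This is the odd-max-bit function \cite{Beigel}.
\item $\IP_k(y,z)=y_1z_1+\dots+y_kz_k \pmod 2$, for $y,z\in\F_2^k$.
\end{itemize}
We say that $f$ \emph{contains} $h$ if $f\circ L\in\{h,1-h\}$ for some affine map $L$. None of the three functions above is invariant under a nonzero translation. So for them $L$ is necessarily injective, and $f\circ L$ is the restriction of $f$ to an affine subspace.

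\begin{theorem}[Main theorem]\label{thm:main}
For every $k\ge2$ there is an $\ell=\ell(k)$ such that every $f:\F_2^n\to\{0,1\}$ satisfies at least one of the following.
\begin{enumerate}
\item $f$ contains $\BALL_k$, $\OMB_k$ or $\IP_k$. In this case $\|f\|_A\ge\frac14\sqrt k-1$.
\item The support of $f$ has coset complexity at most $\ell$. In this case $\|f\|_A\le3^\ell$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} implies Theorem~\ref{thm:GS}. It also shows that a large spectral norm, which is a global quantity, is always visible on a subspace of bounded dimension. This gives a gap in the possible growth rates.

\begin{corollary}\label{cor:gap}
Let $\mathcal C$ be a class of Boolean functions closed under restriction to affine subspaces, and let $s(n)$ be the largest spectral norm of a member of $\mathcal C$ on $n$ variables. Then $s(n)=O(1)$ or $s(n)=\Omega(\sqrt n)$. The class of restrictions of the balls has $s(n)=\Theta(\sqrt n)$.
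\end{corollary}

\begin{remark}
None of the three families can be omitted, since for large $k$ no member of one family contains the $k$-th member of another. A $j$-dimensional restriction of a ball has at most $j+1$ ones, whereas $\OMB_k$ and $\IP_k$ take each value on at least a quarter of their domain. Restrictions of $\IP_n$ have $\F_2$-degree at most $2$, whereas $\BALL_k$ and $\OMB_k$ have larger degree. Every restriction of $\OMB_n$ of positive dimension is constant on a hyperplane, whereas $\BALL_k$ and $\IP_k$ are not.
\end{remark}

\begin{remark}
It was conjectured in \cite{CHZZ} that a bound on the sign-rank of the matrix $f(x+y)$ bounds the coset complexity. G\"o\"os, Harms, Imbach and Sokolov \cite{GHIS} showed that balls are a counterexample. Inner products have unbounded sign-rank. Thus, by Theorem~\ref{thm:main}, every counterexample contains arbitrarily large balls or arbitrarily large odd-max-bit functions.
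\end{remark}

\paragraph{Arbitrary groups}
Half of the proof of Theorem~\ref{thm:main} uses nothing about $\F_2^n$. Let $G$ be any group. An \emph{alternating product} is a product $g_1g_2^{-1}g_3\cdots g_t$ with $t$ odd.

\begin{definition}[Connectivity]\label{def:conn}
Let $k\ge2$. A set $A\subseteq G$ is \emph{$k$-connected} if for all $a_0,\dots,a_k\in A$ there are an odd $t\ge3$ and distinct indices $i_1,\dots,i_t$ such that $a_{i_1}a_{i_2}^{-1}a_{i_3}\cdots a_{i_t}\in A$.
\end{definition}

In $\F_2^n$ this is the $k$-affine connectivity of \cite{CHZZ}. A \emph{half-graph of order $m$} in $A$ consists of elements $a_1,\dots,a_m,b_1,\dots,b_m$ such that $a_ib_j\in A$ if and only if $i\le j$. The set $A$ is \emph{stable} if the orders of its half-graphs are bounded. We measure stability by $\dim(A)$, the larger of the Littlestone dimensions of the left translates and of the right translates of $A$ (see Section~\ref{sec:basic}).

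\begin{theorem}\label{thm:groups}
Let $k,d\ge2$, let $G$ be a group, and let $A\subseteq G$ satisfy $\dim(A)\le d$. If $A$ and $A^c$ are $k$-connected, then the coset complexity of $A$ is at most
\[
\ell(k,d)=\exp\bigl(d^{O(d)}k\log k\bigr).
\]
If $G$ is Abelian, it is at most $\exp(O(d^6k\log k))$. If $G$ is a topological group and $\{g:Ag=A\}$ is open, then the cosets can be chosen open.
\end{theorem}

For a locally compact group $G$, the Fourier--Stieltjes algebra $B(G)$ consists of the coefficients $u(x)=\langle\pi(x)\xi,\zeta\rangle$ of continuous unitary representations. The norm $\|u\|_{B(G)}$ is the minimum of $\|\xi\|\|\zeta\|$ over such expressions \cite{Eymard}. On $\F_2^n$ it is the spectral norm. We call $A$ an \emph{$(M,\epsilon)$-set} if $\|\1_A-u\|_\infty\le\epsilon$ for some $u$ with $\|u\|_{B(G)}\le M$. The next theorem answers the first question of \cite{CHZZ}, and replaces the tower by the bounds of Theorem~\ref{thm:groups}.

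\begin{theorem}\label{thm:lc}
Let $A$ be an $(M,\epsilon)$-set in a locally compact group $G$, with $\epsilon<\frac12$, and let $k\ge2$.
\begin{enumerate}
\item If $A$ or $A^c$ is not $k$-connected, then $\|\1_A\|_{B(G)}\ge(\frac4\pi-o(1))\ln k$. Here the norm is infinite if $\1_A\notin B(G)$.
\item Otherwise $A$ has coset complexity at most $\ell(k,d)$, where $d=2+\bigl\lfloor\bigl(\frac{2M+1}{1-2\epsilon}\bigr)^2\bigr\rfloor$.
\end{enumerate}
\end{theorem}

When $\epsilon$ is small enough in terms of $M$, connectivity is automatic. We determine the exponential rate at which this happens.

\begin{theorem}\label{thm:threshold}
Let $M\ge3$.
\begin{enumerate}
\item If $\epsilon\le\frac1{M+5}e^{-\pi(M+5)/4}$, then every $(M,\epsilon)$-set in every locally compact group has coset complexity bounded in terms of $M$.
\item If $\epsilon=3e^{-\pi M/4}$, then the groups $\F_2^n$ contain $(M,\epsilon)$-sets of arbitrarily large coset complexity.
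\end{enumerate}
\end{theorem}

\subsection{Historical remarks and the general picture}

Cohen \cite{Cohen} proved that, for Abelian $G$, the idempotents of $B(G)$ are the indicators of sets of finite coset complexity. Host \cite{Host} removed commutativity. Uniform bounds are due to Green and Sanders \cite{GS1,GS2} and to Sanders \cite{Sanders11}. Recently Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN} proved the analogous theorem for Schur multipliers. They also present Carenini's deduction that an $(M,2^{-32M^2-5})$-set in a finite group is a signed sum of $\exp(O(M^4))$ cosets. That bound on the number of cosets is much better than the one in Theorem~\ref{thm:threshold}, but it requires a smaller error.

All these results assume a bound on a norm. Connectivity appears in them as an intermediate step \cite{GS1,GS2,Sanders11}, and it goes back to M\'ela \cite{Mela}. M\'ela also showed, for Abelian groups, that the critical error is $e^{-\Theta(M)}$. Our proof of Theorem~\ref{thm:threshold} uses his method of test polynomials and Riesz products. We do not know of an earlier determination of the constant, or of an earlier forbidden-restriction theorem for the spectral norm.

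Stability alone does not bound the coset complexity, as balls show; see \cite{Sanders20} for a comparison of the two notions. It does imply that a set is close to a union of cosets \cite{TW,CPT}. The model for Theorem~\ref{thm:groups} is the theorem of Hrushovski and Pillay \cite{HP} that in a one-based stable group all definable sets are Boolean combinations of cosets. Their hypothesis concerns an entire first-order theory, whereas ours concerns a single set. The identity $pp^*p=p$ behind our argument is the partial isometry identity that arises for limits of unitaries in Host's setting. Its relation to one-basedness is studied in \cite{BIT}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and $e$ for the identity of $G$. The group acts on functions $\phi:G\to\{0,1\}$ by
\[
(g\phi)(y)=\phi(yg).
\]
This is a left action, and $\Stab(\phi)=\{g:g\phi=\phi\}$ is a subgroup. Every right coset is a left coset of a conjugate subgroup, so the side does not affect coset complexity.

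\subsection{Proof overview}

\paragraph{Stable connected sets}
Take many elements of $A$. By stability, we can pass to a subset on which the value of $\1_A$ at a random alternating product is almost determined by the length of the product. A rank argument shows that the values stop changing after $d$ steps, and that the subset then lies in one coset. Connectivity forces the eventual value to be $1$. A greedy argument turns this into a cover of $A$ by boundedly many cosets. We then repeat inside each coset, and a Littlestone dimension drops each time. No additive energy or finiteness is needed.

\paragraph{The three functions}
It remains to prove that a function avoiding the three functions is stable. Limits of translations form a semigroup, and a long half-graph gives two elements that do not commute. The powers of a single element produce symmetric functions. Avoiding $\BALL$ and $\IP$ then forces the identity $T^3=T$. A semigroup with this identity is commutative unless it has two idempotents whose products depend only on the first factor, or only on the last. Such a pair produces $\OMB$.

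\section{Basic facts}\label{sec:basic}

Let $\cF$ be a family of Boolean functions on a set $Y$. Its \emph{Littlestone dimension} is defined recursively. We have $\Ldim(\emptyset)=-1$, and $\Ldim(\cF)\ge0$ if $\cF\ne\emptyset$. We have $\Ldim(\cF)\ge t+1$ if, for some $y$, both subfamilies $\{\phi\in\cF:\phi(y)=b\}$, $b\in\{0,1\}$, have dimension at least $t$. Thus dimension at least $t$ is witnessed by a \emph{shattered tree} of depth $t$. Its internal nodes are points, and each of its $2^t$ leaves is a member of $\cF$ taking the values prescribed by its branch. Directly from the definition:
\begin{equation}\label{eq:drop}
\text{if $0\le\Ldim(\cF)<\infty$, then for each $y$ one of the two subfamilies has smaller dimension.}
\end{equation}
For $A\subseteq G$ we let $\dim(A)$ be the larger of the dimensions of $\{y\mapsto\1_A(yg)\}_{g\in G}$ and $\{x\mapsto\1_A(hx)\}_{h\in G}$. We use two standard results.
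\begin{itemize}
\item If $A$ has no half-graph of order $m$, then $\dim(A)\le2^{O(m)}$ \cite[Lemma 6.7.9]{Hodges}.
\item For every $d\ge1$ there is an odd $s=O(d)$ with the following property \cite{VC}. Given a set system of VC dimension at most $d$ and a finitely supported probability measure, there are $s$ points of the support, with repetitions allowed, whose empirical measure is within $\frac14$ of the given measure on every set of the system.
\end{itemize}
The VC dimension is at most the Littlestone dimension.

The next lemma is the construction of excellent sets of Malliaris and Shelah \cite{MS}. Versions of it were used for Schur multipliers in \cite{GH,BGHJN}.

\begin{lemma}\label{lem:const}
Let $(\psi_i)_{i\in I}$ be a finite nonempty family of Boolean functions on $Y$ of Littlestone dimension at most $d$, and let $0<\theta<1$. There are $J\subseteq I$ with $|J|\ge\theta^d|I|$ and $\phi:Y\to\{0,1\}$ such that $\Pr_{i\in J}[\psi_i(y)\ne\phi(y)]\le\theta$ for all $y$.
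\end{lemma}

\begin{proof}
By \eqref{eq:drop}, choose $\phi(y)$ so that the functions disagreeing with $\phi$ at $y$ form a family of smaller dimension. If for some $y$ they make up more than a $\theta$ fraction of the indices, pass to them and repeat. This happens at most $d$ times.
\end{proof}

\begin{lemma}\label{lem:norms}
We have $\frac12\sqrt k\le\|\BALL_k\|_A\le\sqrt{k+1}$, $\|\OMB_k\|_A\ge k/4$, and $\|\IP_k\|_A\ge(2^k-1)/2$.
\end{lemma}

\begin{proof}
The first statement is in \cite[Lemma 3]{CHZZ}. The third holds because $1-2\,\IP_k$ has $4^k$ Fourier coefficients of absolute value $2^{-k}$.

For the second, let $V_i$ be the span of the first $i$ standard vectors. Then $\OMB_k=-\sum_{i=0}^{k'}(-1)^i\1_{V_i}$, where $k'$ is the odd member of $\{k-1,k\}$. For $0\le j<k$, each of the $2^{k-j-1}$ characters in $V_j^\perp\setminus V_{j+1}^\perp$ has a coefficient of absolute value $2^{-k}|\sum_{i\le j}(-2)^i|\ge2^{j-k-1}$. So each $j$ contributes at least $\frac14$.
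\end{proof}

\begin{lemma}\label{lem:ball}
If $A\subseteq\F_2^n$ and $\1_A$ does not contain $\BALL_k$, then $A$ and $A^c$ are $k$-connected.
\end{lemma}

\begin{proof}
Suppose that $a_0,\dots,a_k$ violate Definition~\ref{def:conn} for $B\in\{A,A^c\}$, and let $L(z)=a_0+\sum_iz_i(a_0+a_i)$. If $|z|\le1$, then $L(z)$ is one of the $a_i$. Otherwise it is a sum of an odd number, at least three, of the $a_i$ with distinct indices. Hence $\1_B\circ L=\BALL_k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:groups}}

Throughout this section $f=\1_A$ satisfies the hypotheses of Theorem~\ref{thm:groups}. Set
\[
m=2^{d+1},\qquad \eta=\frac1{10\,d\,m\,(k+1)!},\qquad N=\bigl\lceil4\eta^{-(d+1)^{d+1}}\bigr\rceil .
\]
If $G$ is Abelian, take $N=\lceil4\eta^{-(d+1)^2}\rceil$ instead.

\subsection{Part I: Random alternating products}

Let $Z$ be the set of all $\phi:G\to\{0,1\}$ that agree, on each set of at most $m$ points, with some translate $gf$. It contains $f$ and is $G$-invariant. It has two further properties.
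\begin{itemize}
\item $\Ldim(Z)\le d$. Indeed, in a shattered tree of depth $d+1$ each leaf is tested at $d+1\le m$ points, so it can be replaced by a translate of $f$.
\item If $\psi$ is a random member of $Z$ and $\Pr[\psi(y)\ne\phi(y)]<1/m$ for all $y$, then $\phi\in Z$. This is the union bound.
\end{itemize}

\begin{lemma}\label{lem:rank}
There is a $G$-invariant function $\rho:Z\to\{0,\dots,d\}$ with the following property. For each $\phi\in Z$ there is a set $F_\phi$ of at most $d$ points such that every $\psi\in Z\setminus\{\phi\}$ agreeing with $\phi$ on $F_\phi$ has $\rho(\psi)<\rho(\phi)$.
\end{lemma}

\begin{proof}
Let $Z[\phi,F]$ consist of the members of $Z$ that agree with $\phi$ on $F$. Let $\rho(\phi)$ be the least $r\ge0$ for which some $F$ satisfies $|F|\le d-r$ and $\Ldim Z[\phi,F]\le r$. The value $r=d$ qualifies, with $F=\emptyset$. The definition is $G$-invariant. Let $F_\phi$ be a witness for $r=\rho(\phi)$.

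Suppose that $\psi\in Z[\phi,F_\phi]$ and $\psi(y)\ne\phi(y)$. Then $r\ge1$. Put $F=F_\phi\cup\{y\}$, so that $|F|\le d-(r-1)$. By \eqref{eq:drop}, one of $Z[\phi,F]$ and $Z[\psi,F]$ has dimension at most $r-1$. By minimality of $r$ it is the second, and so $\rho(\psi)\le r-1$.
\end{proof}

Let $\sigma_t=1$ for odd $t$ and $\sigma_t=-1$ for even $t$.

\begin{lemma}\label{lem:chain}
For all $x_1,\dots,x_N\in G$ there are $I\subseteq[N]$ with $|I|\ge2$, and functions $\phi_0=f,\phi_1,\phi_2,\ldots$, such that:
\begin{enumerate}
\item for $1\le t\le d$ and all $y$, we have $\Pr_{i\in I}[(x_i^{\sigma_t}\phi_{t-1})(y)\ne\phi_t(y)]\le2\eta$;
\item for $t>d$ and all $i\in I$, we have $x_i^{\sigma_t}\phi_{t-1}=\phi_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find $I_*\subseteq[N]$ with $|I_*|\ge4$, and $\phi_1,\dots,\phi_{d+1}\in Z$, such that
\begin{equation}\label{eq:first}
\Pr_{i\in I_*}[(x_i^{\sigma_t}\phi_{t-1})(y)\ne\phi_t(y)]\le\eta\qquad(1\le t\le d+1,\ y\in G).
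\end{equation}
Put $\theta_t=\eta^{(d+1)^{d+1-t}}$ and $I_0=[N]$. For $t=1,\dots,d+1$, apply Lemma~\ref{lem:const} with $\theta=\theta_t$ to $(x_i^{\sigma_t}\phi_{t-1})_{i\in I_{t-1}}$. This gives $I_t$ and $\phi_t$, and $\phi_t\in Z$ because $\theta_t<1/m$. Let $I_*=I_{d+1}$. For $0\le t\le d+1$ we have
\[
|I_*|/|I_t|\ge\prod_{j>t}\theta_j^d=\theta_t/\eta .
\]
This gives \eqref{eq:first}, and for $t=0$ it gives $|I_*|\ge4$.

If $G$ is Abelian, two applications suffice. For $x\in G$ define $\hat x:Z\to\{0,1\}$ by $\hat x(\psi)=\psi(x)$. The family $\{\hat x\}$ has dimension at most $d$. Indeed, a shattered tree of depth $d+1$ has $m$ leaves, so its nodes could be replaced by translates of $f$, contradicting $\dim(A)\le d$. Apply Lemma~\ref{lem:const} to the functions $\widehat{x_i}$ with $\theta=\eta^{d+1}$, and then to the remaining $\widehat{x_i^{-1}}$ with $\theta=\eta$. The resulting set $I_*$ has size at least $\eta^{d(d+1)+d}N\ge4$. For each $\psi\in Z$, each of $\psi(x_i)$ and $\psi(x_i^{-1})$ is constant on all but an $\eta$ fraction of $I_*$. Since $(x^{\pm1}\psi)(y)=(y\psi)(x^{\pm1})$ and $y\psi\in Z$, we can successively define $\phi_t\in Z$ by majority so that \eqref{eq:first} holds.

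In both cases, $\rho$ takes only $d+1$ values, so $\rho(\phi_j)\le\rho(\phi_{j-1})$ for some $j\le d+1$. Let $I$ consist of the $i\in I_*$ for which $x_i^{\sigma_j}\phi_{j-1}$ agrees with $\phi_j$ on $F_{\phi_j}$. Then $|I|\ge(1-d\eta)|I_*|\ge|I_*|/2$. For $i\in I$ the function $x_i^{\sigma_j}\phi_{j-1}$ has rank $\rho(\phi_{j-1})\ge\rho(\phi_j)$. By Lemma~\ref{lem:rank} it equals $\phi_j$. Consequently $x_i^{\sigma_{j+1}}\phi_j=\phi_{j-1}$ as well.

Now redefine $\phi_t=\phi_{t-2}$ for $t>j$. The identity in (ii) holds for all $t\ge j$, and the errors for $t<j$ have at most doubled.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $x_1,\dots,x_N\in G$ satisfy $f(x_i)=b$ for all $i$. There are $I\subseteq[N]$ with $|I|\ge2$, and $\phi:G\to\{0,1\}$, such that:
\begin{enumerate}
\item the elements $x_i$, $i\in I$, lie in one right coset of $\Stab(\phi)$;
\item if $w$ is an alternating product of $2d+1$ elements $x_i$, whose indices are independent and uniform in $I\setminus\{\max I\}$, then $\Pr[f(yw)\ne\phi(y)]\le4d\eta$ for all $y$;
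\item $\phi(e)=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:chain} and let $\phi=\phi_{2d+1}$. By part (ii) of that lemma, $\phi_{t+2}=\phi_t$ for $t\ge d$, and $x_i^{-1}\phi=\phi_{2d+2}$ for all $i\in I$. Hence $x_{i'}x_i^{-1}\in\Stab(\phi)$ for $i,i'\in I$, which proves (i).

Let $g_1,g_2,\ldots$ be independent elements $x_i$, with $i$ uniform in $I\setminus\{\max I\}$. Discarding one index at most doubles the error probabilities in Lemma~\ref{lem:chain}. Put $w_0=e$ and $w_t=g_t^{\sigma_t}w_{t-1}$. We claim that for all $t$ and $y$,
\begin{equation}\label{eq:words}
\Pr[f(yw_t)\ne\phi_t(y)]\le4\eta\min(t,d).
\end{equation}
To see this, condition on $g_t$ and apply the statement for $t-1$ at the point $yg_t^{\sigma_t}$. It compares $f(yw_t)$ with $\phi_{t-1}(yg_t^{\sigma_t})=(g_t^{\sigma_t}\phi_{t-1})(y)$. This differs from $\phi_t(y)$ with probability at most $4\eta$ if $t\le d$, and never if $t>d$. The claim follows, and so does (ii).

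Since $f(w_1)=b$ always, $\phi_1(e)=b$. Suppose that $\phi(e)\ne b$. Then there is a largest odd $t$ with $\phi_t(e)=b$. Let $a_0,\dots,a_k$ be independent copies of $w_t$. An alternating product of $t'$ of them, with distinct indices, is distributed as $w_{tt'}$. There are fewer than $3(k+1)!$ such products, counting those with $t'=1$, and $3(k+1)!\cdot4d\eta<1$. By \eqref{eq:words}, there is an outcome in which $f$ equals $\phi_{tt'}(e)$ at each of them. In this outcome $f(a_i)=b$ for all $i$, while $f\neq b$ at every product with $t'\ge3$. This contradicts the $k$-connectivity of $f^{-1}(b)$.
\end{proof}

\subsection{Part II: Induction}

For a subgroup $K\le G$, let $\cF_K$ be the family of functions $x\mapsto f(hx)$ on $G$, with $h\in K$. Define the \emph{height} of $K$ as $\hgt(K)=\Ldim(\cF_K)\in\{0,\dots,d\}$. Let $\cF_K^{x,b}$ be the subfamily taking the value $b$ at $x$.

Consider a coset $C=Kx_0$. By \eqref{eq:drop} there is a $b$ with $\Ldim(\cF_K^{x_0,b})<\hgt(K)$. For $v\in K$, the substitution $\psi\mapsto\psi(v\,\cdot)$ maps $\cF_K^{vx_0,b}$ onto $\cF_K^{x_0,b}$, and it only permutes the points. Hence
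\begin{equation}\label{eq:rare}
\Ldim(\cF_K^{x,b})<\hgt(K)\qquad\text{for all }x\in C .
\end{equation}
Fix such a $b$, and let $E=\{x\in C:f(x)=b\}$. If $\hgt(K)=0$, then the families in \eqref{eq:rare} are empty, and so is $E$.

Let $s=O(d)$ be the sample size from Section~\ref{sec:basic}, and put $q=(2d+1)s+1$.

\begin{lemma}[Main lemma]\label{lem:cover}
The set $E$ is covered by at most $N^q$ cosets $K'x\subseteq C$ with $K'\le K$ and $\hgt(K')<\hgt(K)$. If $K$ and $\Stab(f)$ are open, then so is each $K'$.
\end{lemma}

\begin{proof}
A tuple in $C^q$ determines a coset as follows. Split its first $q-1$ entries into $s$ consecutive groups, and let $w^{(1)},\dots,w^{(s)}$ be their alternating products. Let $\phi$ be the pointwise majority of $w^{(1)}f,\dots,w^{(s)}f$, and let $K'=K\cap\Stab(\phi)$. The coset is $K'x$, where $x$ is the last entry. Call it \emph{admissible} if $\hgt(K')<\hgt(K)$. The group $\Stab(\phi)$ contains a finite intersection of conjugates of $\Stab(f)$, which gives the assertion about openness.

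Choose $x_1,x_2,\ldots\in E$ greedily, so that $x_i$ lies in no admissible coset determined by a tuple of earlier elements. If this stops before $N$ elements have been chosen, we have the required cover. Suppose instead that $x_1,\dots,x_N$ are chosen. Take $I$, $\phi$ and $w$ from Lemma~\ref{lem:generic}, and let $i=\max I$ and $K'=K\cap\Stab(\phi)$.

\emph{The height drops.} For $h\in K'$ we have $\phi(h)=(h\phi)(e)=\phi(e)=b$. Take a tree of depth $\hgt(K')$ shattered by $\cF_{K'}$, with leaves given by $h_1,\dots,h_r\in K'$, where $r\le2^d$. Since $2^d\cdot4d\eta<1$, some outcome of $w$ satisfies $f(h_jw)=b$ for all $j$. The same tree is then shattered by $\cF_K^{w,b}$. A coset is closed under alternating products, so $w\in C$. By \eqref{eq:rare}, $\hgt(K')<\hgt(K)$.

\emph{The coset is determined by earlier elements.} The sets $\{x:f(yx)=1\}$, $y\in G$, have VC dimension at most $d$, and $4d\eta+\frac14<\frac12$. So there are $s$ outcomes $w^{(1)},\dots,w^{(s)}$ of $w$ such that, for every $y$, the majority of the values $f(yw^{(j)})$ is $\phi(y)$. These outcomes are alternating products of elements preceding $x_i$. Take any $i'\in I\setminus\{i\}$. Then $K'x_{i'}$ is an admissible coset determined by a tuple of elements preceding $x_i$.

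By Lemma~\ref{lem:generic}(i), and because $x_i,x_{i'}\in C$, this coset contains $x_i$. That contradicts the choice of $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Define $\ell_0=0$ and $\ell_r=N^q(1+\ell_{r-1})$. We claim that if $C=Kx_0$ and $\hgt(K)\le r$, then $A\cap C$ lies in the Boolean algebra generated by $C$ and at most $\ell_r$ further cosets.

The set $A\cap C$ is either $E$ or $C\setminus E$. For $r=0$ the set $E$ is empty. For $r>0$ it is the union of the sets $C'\cap f^{-1}(b)$, where $C'$ ranges over the cosets of Lemma~\ref{lem:cover}. The induction hypothesis applies to each $C'$, and the claim follows.

Taking $C=G$ bounds the coset complexity by $\ell_d\le(2N^q)^d$. All the subgroups used are open when $\Stab(f)$ is. Finally, $q=O(d^2)$ and $\log(1/\eta)=O(d+k\log k)$, which gives both stated bounds.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

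Fix $k\ge2$. Call a Boolean function on a vector space over $\F_2$ \emph{free} if it contains none of $\BALL_k$, $\OMB_k$ and $\IP_k$. Freeness is preserved by composition with affine maps. It is also preserved by pointwise limits, since a copy of one of the three functions involves finitely many points.

\subsection{Part I: Symmetric functions}

\begin{lemma}\label{lem:sym}
Let $b_0,b_1,\ldots\in\{0,1\}$. If $z\mapsto b_{|z|}$ is free on $\F_2^n$ for every $n$, then $b_{t+2}=b_t$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Call an integer-valued function on $\F_2^r$ a \emph{weight} if it is a finite sum of affine forms, each regarded as taking the integer values $0$ and $1$. Repetitions and constant forms are allowed. A weight $W$ equals $|L(\cdot)|$ for an affine map $L$, so $b_{W(\cdot)}$ is free.

\emph{The sequence is eventually periodic.} Let $r=2k$. Write $2^r\,\IP_k=\sum_\chi c_\chi\chi$, where the $c_\chi$ are integers with $|c_\chi|\le2^r$. We have $c_\chi\chi=|c_\chi|(2l_\chi-1)$ for an affine form $l_\chi$. Therefore $t+2^r\,\IP_k$ is a weight for every $t\ge4^r$. If $b_t\ne b_{t+2^r}$, this weight produces $\IP_k$ or its negation. So $2^r$ is an eventual period.

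\emph{The eventual period can be reduced to $2$.} Suppose that $4j$ is an eventual period. For bits $y,z$ we have the integer identity
\[
y+z+(1\oplus y\oplus z)=1+2yz .
\]
Hence $t+2j\sum_{i\le k}y_iz_i$ is a weight for every $t\ge jk$. For large $t$, the free function that it produces equals $b_t$ where $\IP_k=0$, and $b_{t+2j}$ where $\IP_k=1$. Thus $2j$ is an eventual period. Starting from $2^r$ and repeating, we reach $2$.

\emph{There are no exceptions.} Otherwise, let $t\ge1$ be the largest index with $b_t\ne b_{t+2}$. On $\F_2^k$ consider the weight
\[
W(z)=(t-1)+|z|+(1\oplus z_1\oplus\dots\oplus z_k).
\]
It equals $t$ when $|z|\le1$, and belongs to $\{t+2,t+4,\dots\}$ otherwise. So $b_{W(\cdot)}$ is $\BALL_k$ or its negation, a contradiction.
\end{proof}

\subsection{Part II: Limits of translations}

The following is a special case of Clifford's structure theory \cite{Clifford}. We include a direct proof.

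\begin{lemma}\label{lem:semi}
Let $\cE$ be a semigroup in which $x^3=x$ for all $x$. If $\cE$ is not commutative, then it has distinct idempotents $P,Q$ such that
\[
(PQ,QP)=(Q,P)\qquad\text{or}\qquad(PQ,QP)=(P,Q).
\]
\end{lemma}

\begin{proof}
Suppose that there is no such pair. Every square is idempotent. If $a=bu$ and $b=av$, then $a^2b=b$ and $b^2a=a$. So $a^2b^2=b^2$ and $b^2a^2=a^2$, and hence $a^2=b^2$. Symmetrically, $a^2=b^2$ if $a=ub$ and $b=va$. Now $xy=(xyx)(yxy)$ and $yx=(yxy)(xyx)$. The two observations give
\[
(xy)^2=(xyx)^2=(yx)^2 .
\]
Let $P$ be idempotent, and put $g=(Px)^2=(xP)^2$, so that $g=gP=Pg$. Then $Px=Pxg=PxgP=PxP$, and likewise $xP=gxP=PgxP=PxP$. So all squares are central. Finally,
\[
xy=xy(xy)^2=xy(yx)^2=xy^2xyx=x^2y^3x=yx^3=yx .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stable}
There is an $m=m(k)$ such that the support of a free function on $\F_2^n$ has no half-graph of order $m$.
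\end{lemma}

\begin{proof}
Suppose that for every $m$ some free function $f_m$ has a half-graph of order $m$. Let $V$ be the vector space with basis $a_1,b_1,a_2,b_2,\ldots$. Pull $f_m$ back to $V$ by a linear map that sends the first $2m$ basis vectors to the elements of its half-graph. Since $V$ is countable, a subsequence converges pointwise. The limit is a free function $f:V\to\{0,1\}$ such that
\begin{equation}\label{eq:half}
f(a_i+b_j)=1\iff i\le j .
\end{equation}

Let $\Omega$ be the set of all free functions on $V$. For an ultrafilter $p$ on $V$, define $T_p:\Omega\to\Omega$ by
\[
(T_p\phi)(x)=\lim_{g\to p}\phi(x+g).
\]
The composition $T_pT_{p'}$ is an iterated limit over $g+g'$, so it is again of this form. Thus these maps form a semigroup $\cE$, the Ellis semigroup of the action of $V$ on $\Omega$. Taking $p$ along the $a_i$ and $p'$ along the $b_j$, both nonprincipal, \eqref{eq:half} gives $(T_pT_{p'}f)(0)=1$ and $(T_{p'}T_pf)(0)=0$. So $\cE$ is not commutative.

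We use one observation. For $T_1,\dots,T_n\in\cE$, $\phi\in\Omega$ and $x\in V$,
\begin{equation}\label{eq:sample}
\text{the function }\ z\mapsto(T_1^{z_1}\cdots T_n^{z_n}\phi)(x)\ \text{ is free on }\F_2^n .
\end{equation}
Here $T^0$ is the identity map. Indeed, this function is the iterated limit, over $g_1,\dots,g_n$, of the free functions $z\mapsto\phi(x+\sum_iz_ig_i)$.

Take all the $T_i$ equal to $T$ in \eqref{eq:sample}. Lemma~\ref{lem:sym} then applies to the sequence $(T^t\phi)(x)$, and gives $(T^3\phi)(x)=(T\phi)(x)$. Since $\phi$ and $x$ are arbitrary, $T^3=T$ for all $T\in\cE$.

Let $P\neq Q$ be the idempotents supplied by Lemma~\ref{lem:semi}. After exchanging their names if necessary, there are $\phi$ and $x$ with $(P\phi)(x)=1$ and $(Q\phi)(x)=0$. Let $T_i=P$ for odd $i$ and $T_i=Q$ for even $i$. If $(PQ,QP)=(Q,P)$, every nonempty product of $P$'s and $Q$'s equals its last factor. Therefore
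\[
(Q\,T_1^{z_1}\cdots T_k^{z_k}\phi)(x)=\OMB_k(z).
\]
In the other case, every such product equals its first factor, and the same holds with the factors in reverse order. Either way this contradicts \eqref{eq:sample}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The spectral norm does not increase under composition with an affine map, and negation changes it by at most $1$. So the bound in (i) follows from Lemma~\ref{lem:norms}.

If (i) fails, then $f=\1_A$ is free. By Lemma~\ref{lem:stable}, $\dim(A)$ is bounded in terms of $k$. By Lemma~\ref{lem:ball}, $A$ and $A^c$ are $k$-connected. Theorem~\ref{thm:groups} now gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $s(n)$ is unbounded, then for every $k$ some member of $\mathcal C$ contains one of the three functions of order $k$. Take $k=\lfloor n/2\rfloor$, and choose a member with at least $n$ variables, which is possible because a function containing one of the three functions of order $n$ also contains one of order $k$. Restrict it to an $n$-dimensional affine subspace that includes the copy of order $k$. Theorem~\ref{thm:main}(i) gives $s(n)=\Omega(\sqrt n)$.

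An $n$-dimensional restriction of a ball has at most $n+1$ ones. By Parseval's identity and the Cauchy--Schwarz inequality, its norm is at most $\sqrt{n+1}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:lc} and~\ref{thm:threshold}}

The first lemma is the usual perceptron argument.

\begin{lemma}\label{lem:perceptron}
If $A$ is an $(M,\epsilon)$-set with $\epsilon<\frac12$, then $\dim(A)\le\bigl(\frac{2M+1}{1-2\epsilon}\bigr)^2$ and $\Stab(\1_A)$ is open.
\end{lemma}

\begin{proof}
Write the approximating function as $u(x)=\langle\pi(x)\xi,\zeta\rangle$, with $\|\xi\|,\|\zeta\|\le\sqrt M$. For $h$ near $e$ and all $y$,
\[
|u(yh)-u(y)|\le\|\pi(h)\xi-\xi\|\,\|\zeta\|<1-2\epsilon .
\]
So $h\1_A=\1_A$, and the stabilizer is open.

Put $\alpha_x=(\pi(x)\xi,2^{-1/2})$ and $\beta_y=(\pi(y)^*\zeta,-2^{-1/2})$. Their squared norms are at most $M+\frac12$. The number $\operatorname{Re}\langle\alpha_x,\beta_y\rangle$ is at least $\frac12-\epsilon$ if $yx\in A$, and at most $-(\frac12-\epsilon)$ otherwise.

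Descend a shattered tree of depth $t$ whose nodes are points $y$. At the $i$-th node choose a sign $s_i$ so that $\|\sum_{j\le i}s_j\beta_{y_j}\|^2\le i(M+\frac12)$. Follow the branch labelled $1$ if $s_i=1$, and the branch labelled $0$ otherwise. At the leaf $x$ that we reach,
\[
t\bigl(\tfrac12-\epsilon\bigr)\le\operatorname{Re}\Bigl\langle\alpha_x,\sum_js_j\beta_{y_j}\Bigr\rangle\le\bigl(M+\tfrac12\bigr)\sqrt t .
\]
This bounds $t$ as claimed. The other family of translates is handled symmetrically.
\end{proof}

\begin{lemma}\label{lem:mela}
Let $\lambda=M+5$. If $\epsilon\le\lambda^{-1}e^{-\pi\lambda/4}$ and $k\ge2\lambda^3e^{\pi\lambda/4}$, then every $(M,\epsilon)$-set and its complement are $k$-connected.
\end{lemma}

\begin{proof}
Let $B$ be the set or its complement. In both cases $\1_B$ is within $\epsilon$ of some $u(x)=\langle\pi(x)\xi,\zeta\rangle$ with $\|\xi\|\|\zeta\|\le M+1$. Suppose that $a_0,\dots,a_k\in B$ violate connectivity. Let $T=\frac1{k+1}\sum_i\pi(a_i)$, and for odd $t$ let
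\[
c_t=\bigl\langle T(T^*T)^{(t-1)/2}\xi,\zeta\bigr\rangle .
\]
This is the mean of $u$ over alternating products of $t$ independently chosen $a_i$. The probability of a repeated index is at most $t^2/k$. Hence $|c_1-1|\le\epsilon$, and $|c_t|\le\epsilon+t^2/k$ for $t\ge3$.

Put $r=1-1/\lambda$, and consider the odd function
\[
P(x)=\sin(\lambda\artanh(rx))=\sum_{t\text{ odd}}p_tx^t .
\]
We have $p_1=\lambda-1$ and $|P|\le1$ on $[-1,1]$. On the open unit disc $|\operatorname{Im}\artanh|<\pi/4$, so Cauchy's estimate gives $|p_t|\le e^{\pi\lambda/4}r^t$. If $T=U|T|$ is the polar decomposition, then $\sum_tp_tT(T^*T)^{(t-1)/2}=UP(|T|)$ has norm at most $1$. Using $\sum_tr^t\le\lambda$ and $\sum_tt^2r^t\le2\lambda^3$, we obtain
\[
M+1\ge\Bigl|\sum_tp_tc_t\Bigr|\ge\lambda-1-e^{\pi\lambda/4}\Bigl(\lambda\epsilon+\frac{2\lambda^3}k\Bigr)\ge\lambda-3=M+2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
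For (i), apply Lemma~\ref{lem:mela} with $\epsilon=0$ and $\lambda=\|\1_A\|_{B(G)}+5$. It gives $k<2\lambda^3e^{\pi\lambda/4}$. Part (ii) follows from Lemma~\ref{lem:perceptron} and Theorem~\ref{thm:groups}.
\end{proof}

\begin{remark}
In any discrete group, coset complexity $\ell$ implies $\|\1_A\|_{B(G)}\le3^\ell$. So Lemmas~\ref{lem:perceptron} and~\ref{lem:mela} give a converse to Theorem~\ref{thm:groups}. A set has finite coset complexity if and only if it is stable and, for some $k$, it and its complement are $k$-connected.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Part (i) follows from Lemma~\ref{lem:mela} and Theorem~\ref{thm:lc}(ii).

For (ii), let $A=\{z\in\F_2^n:|z|=1\}$. Its indicator differs from $\BALL_n$ at one point, so its spectral norm, and hence its coset complexity, tends to infinity with $n$. For $s\in[-1,1]$, the function $z\mapsto s^{|z|}$ has nonnegative Fourier coefficients and spectral norm $1$. We combine these functions with the weights of M.~Riesz's interpolation formula. For $j\in\Z$, put
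\[
w_j=\frac{(j+\frac12)\pi}M,\qquad c_j=\frac{(-1)^j}{Mw_j^2},\qquad u(z)=\sum_{j\in\Z}c_j(\tanh w_j)^{|z|}.
\]
Since $\sum_j(j+\frac12)^{-2}=\pi^2$, we have $\|u\|_A\le\sum_j|c_j|=M$.

Let $F(w)=(\tanh w)^{|z|}$. It is analytic and bounded by $1$ on the strip $|\operatorname{Im}w|\le\pi/4$, and $F'(0)=\1_A(z)$. The function $F(w)/(w^2\cos Mw)$ has residue $F'(0)$ at $0$, and residue $-c_jF(w_j)$ at $w_j$. Integrate it around the part of the strip with $|\operatorname{Re}w|\le R\pi/M$, where $R$ is an integer. On the vertical sides $|\cos Mw|\ge1$, so their contribution tends to $0$ as $R\to\infty$. On each horizontal side $|\cos Mw|\ge\sinh(\pi M/4)$ and $\int|w|^{-2}|dw|\le4$. Hence
\[
|\1_A(z)-u(z)|\le\frac4{\pi\sinh(\pi M/4)}\le3e^{-\pi M/4}.\qedhere
\]
\end{proof}

\section{Concluding remarks and open problems}

\begin{itemize}
\item Our proof of Theorem~\ref{thm:main} gives no explicit bound on $\ell(k)$, because Lemma~\ref{lem:stable} uses compactness. How fast does $\ell(k)$ grow?

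\item Theorem~\ref{thm:groups} is doubly exponential in $d$ for non-Abelian groups. The loss comes from the nested refinements in Lemma~\ref{lem:chain}. Does a singly exponential bound hold in all groups?

\item What is the list of unavoidable restrictions over $\F_p$ for odd $p$? Theorem~\ref{thm:groups} applies unchanged, so only an analogue of Lemma~\ref{lem:stable} and a classification of the disconnected patterns are needed.

\item Which functions avoid just $\BALL_k$ and $\IP_k$? The proof of Lemma~\ref{lem:stable} shows that their Ellis semigroups satisfy $T^3=T$. A description of them would include all connected sets of bounded VC dimension.

\item We do not describe the functions of bounded approximate spectral norm that do contain large balls. That problem from \cite{CHZZ} is not addressed by our methods.
\end{itemize}

\end{document}
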